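# The Lang–Rohrlich conjecture at every place of every global function field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all algebraic relations among the special values of the arithmetic, geometric and two-variable gamma functions of an arbitrary global function field, in any one of its completions. For $\mathbb F_q[\theta]$ this solves the $v$-adic Lang–Rohrlich problem for Thakur's geometric gamma function. It also settles a conjecture of Chang, Wei and Yu on the transcendence of individual $v$-adic values: the conjecture holds for $q\ge5$, and we list all exceptions for $q\le4$.

## 1. Introduction

### 1.1. Previous results

Let $A=\mathbb F_q[\theta]$ and $k=\mathbb F_q(\theta)$, and let $v\in A$ be monic and irreducible. For a $v$-adic integer $a$, put $a_\flat=a$ if $a$ is a unit and $a_\flat=1$ otherwise. Thakur's $v$-adic geometric gamma function [T1], an analogue of Morita's $p$-adic gamma function, is
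$$\Gamma_v^{\rm geo}(x)=\frac1{x_\flat}\prod_{n\ge0}\ \prod_{a\text{ monic},\ \deg a=n}\frac{a_\flat}{(x+a)_\flat}.$$
There are also arithmetic and two-variable gamma functions. All three have $\infty$-adic and $v$-adic versions, and make sense over any global function field [G, T1, T2]. The Lang–Rohrlich problem asks for all algebraic relations among their values at rational arguments. The best previous results are as follows.

* **$\mathbb F_q[\theta]$ at $\infty$.** The problem was solved by Anderson–Brownawell–Papanikolas [ABP] for geometric values, by Chang–Papanikolas–Thakur–Yu [CPTY] for arithmetic values, and by Wei [W1] for all three kinds together.
* **$\mathbb F_q[\theta]$ at $v$, arithmetic values.** It was solved by Chang–Wei–Yu [CWY]. Adam obtained the essential case independently by Mahler's method (see [CWY, §1.4]).
* **$\mathbb F_q[\theta]$ at $v$, geometric and two-variable values.** Gross–Koblitz formulas of Thakur [T2, §8.6] and T.-W. Chang [Ch] show that certain monomials are algebraic. Chang, Wei and Yu [CWY, §1.4] conjectured that, for a reduced fraction $a/\mathfrak n$ with $v\nmid\mathfrak n$, the value $\Gamma_v^{\rm geo}(a/\mathfrak n)$ is algebraic if and only if $\mathfrak n\mid v-1$. Wei [W2] recently identified the geometric values as crystalline periods. He proposed a $v$-adic Lang–Rohrlich conjecture for them and left it open [W2, §1.5].
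* **Other base rings.** Particular values were related to periods of Drinfeld modules in [T1]. I know of no determination of the algebraic relations, at any place.

### 1.2. The $v$-adic geometric gamma function

Write $\alpha\sim\beta$ if $\alpha/\beta$ is nonzero and algebraic over $k$. Up to $\sim$, the value $\Gamma_v^{\rm geo}(x)$ at a rational $x$ depends only on $x\bmod A$.

**Theorem A.** *Let $\mathfrak n\in\mathbb F_q[\theta]$ be monic, nonconstant and prime to $v$. In $(A/\mathfrak n)^\times$, let $f$ be the order of $v$, and let $f'$ be the order of the subgroup generated by $v$ and $\mathbb F_q^\times$.*

1. *We have*
$$\operatorname{trdeg}_k k\big(\Gamma_v^{\rm geo}(x):x\in\mathfrak n^{-1}A\big)=\#(A/\mathfrak n)^\times\cdot\Big(1-\frac1{q-1}-\frac1f+\frac1{f'}\Big).$$
2. *All algebraic relations among these values follow from monomial relations. A monomial $\prod\Gamma_v^{\rm geo}(x)^{m_x}$ is algebraic if and only if $\sum m_x[x]\in\mathbb Q[\mathfrak n^{-1}A/A]$ lies in the span of the reflection, multiplication and Gross–Koblitz elements*
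$$\sum_{\epsilon\in\mathbb F_q^\times}[\epsilon x],\qquad[\mathfrak d x]-\sum_{\deg a<\deg\mathfrak d}\Big[x+\frac a{\mathfrak d}\Big]\quad(\mathfrak d\mid\mathfrak n\text{ monic}),\qquad\sum_{i=0}^{f-1}[v^ix].$$
3. *For $a$ prime to $\mathfrak n$, the value $\Gamma_v^{\rm geo}(a/\mathfrak n)$ is algebraic if and only if $v\equiv1\pmod{\mathfrak n}$, except in these cases:*
   * *$q=2$;*
   * *$q\in\{3,4\}$ and $\mathfrak n=T(T-1)$ with $T\in\theta+\mathbb F_q$;*
   * *$q=3$ and $\mathfrak n=\theta^3-\theta$.*

   *In these cases it is algebraic if and only if the remainder of $v$ modulo $\mathfrak n$ is monic.*

For example, when $q=3$ the value $\Gamma^{\rm geo}_{\theta+1}(1/(\theta^2-\theta))$ is algebraic, contrary to the conjecture as stated.

### 1.3. The general theorem

From now on, $k$ is the function field of any smooth projective geometrically connected curve $X/\mathbb F_q$, of genus $g$ and characteristic $p$. Fix a place $\infty$ of any degree $\delta$, and call the other places finite. Let $A$ be the ring of functions regular away from $\infty$, and let $h_A=\#\operatorname{Pic}A$.

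For each place $w$, let $O_w\subset k_w$ be the valuation ring and $q_w$ the size of its residue field. Fix a uniformizer $\pi_w\in k$. Write $a\in k_w^\times$ as
$$a=\pi_w^{\operatorname{ord}_wa}\,\omega_w(a)\,\langle a\rangle_w,\qquad\omega_w(a)^{q_w-1}=1,\quad\langle a\rangle_w\in1+\pi_wO_w.$$
Put $\pi=\pi_\infty$ and $\operatorname{sgn}=\omega_\infty$. Let $\mathbb A=\mathbb A_f\times k_\infty$ be the adele ring, and put $d(z)=-\operatorname{ord}_\infty z_\infty$. Let $\iota_w$ be the idele equal to $\pi_w$ at $w$ and to $1$ elsewhere. For a fractional ideal $\mathfrak a$, let $\hat{\mathfrak a}$ be its closure in $\mathbb A_f$.

A *test function* on $\mathbb A_f\times k_\infty^\times$ is a finite $\mathbb Z$-linear combination of indicator functions of sets $(x+\hat{\mathfrak a})\times bW$. Here $x\in k$, $b\in k_\infty^\times$, and $W\subset k_\infty^\times$ is an open subgroup of finite index.

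Let $\mathcal S=\mathcal S_\infty$ be the group of test functions. For finite $v$, let $\mathcal S_v$ be the subgroup of those supported on $\{z_v\in O_v^\times\}$. Ideles act by $(c\star\Phi)(z)=\Phi(cz)$. Define
$$\zeta(\Phi)=\Big(\sum_{a\in k^\times}\Phi(a)T^{d(a)}\Big)\Big|_{T=1},\qquad\operatorname{St}(\Phi)(c)=\zeta(c\star\Phi)\quad(c\in\mathbb A^\times),$$
$$\Gamma_w(\Phi)=\lim_{n\to\infty}\prod_{a\in k^\times,\ d(a)\le n}\langle a\rangle_w^{\Phi(a)}\in k_w^\times\qquad(\Phi\in\mathcal S_w).$$
In §2 we check that the series is a rational function regular at $1$ and that the limit exists. We call $\operatorname{St}(\Phi)$ the *Stickelberger function* of $\Phi$. When $w$ is fixed, $\bar k$ denotes the algebraic closure of $k$ in a completed algebraic closure $\mathbb C_w$ of $k_w$.

**Theorem B.** *Let $w$ be any place and let $\Phi_1,\dots,\Phi_r\in\mathcal S_w$. Then*
$$\operatorname{trdeg}_kk\big(\Gamma_w(\Phi_1),\dots,\Gamma_w(\Phi_r)\big)=\dim_{\mathbb Q}\sum_i\mathbb Q\operatorname{St}(\Phi_i).$$
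*A monomial $\prod\Gamma_w(\Phi_i)^{m_i}$ is algebraic if and only if $\sum m_i\operatorname{St}(\Phi_i)=0$. These monomial relations generate the ideal of all Laurent polynomial relations over $\bar k$.*

Theorem C (§3) gives generators for the kernel of $\operatorname{St}$. Corollary D (§7) gives the transcendence degrees for the three classical gamma functions, for every $k$, $\infty$ and $w$.

### 1.4. Method and credit

The guiding idea is Wei's [W1]. Gamma values are infinite products of Frobenius twists of algebraic functions, their relations are those of a Stickelberger distribution, and the rank of that distribution is read off from $L$-values at $0$. Wei carries this out with CM $t$-motives built from explicit genus zero Coleman functions.

We replace the explicit functions by an existence statement valid on every curve (Proposition 5). Such interpolation goes back to Coleman, Thakur and Anderson; see [An1] for higher genus. Our adelic language comes from [An2], and Proposition 5 is a weak form of the conjecture made there. It says nothing about the divisor of the interpolating function. Instead, we recover $\operatorname{St}(\Phi)$ from the factorization of partial products at primes of large degree. This step does not depend on $w$.

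The transcendence input is Mahler's method, used in this subject by Denis and Adam, in the form of a theorem of Fernandes [F].

## 2. Counting and convergence

Call $\ell\ge1$ a *period* of $\Phi$ if $\iota_\infty^\ell\star\Phi=\Phi$. Any finitely many test functions have a common period. Given $\ell$, put
$$\varpi=\iota_\infty^\ell,\qquad e=\delta\ell,\qquad Q=q^e,\qquad\psi_m(z)=\mathbf 1_{d(z)\le m+\ell}-Q\,\mathbf 1_{d(z)\le m}.$$
For $\Phi$ of period $\ell$, define the finite sum and product
$$\rho_N(\Phi)=\sum_{a\in k^\times}\Phi(a)\psi_{N\ell}(a),\qquad R_N(\Phi)=\prod_{a\in k^\times}a^{\Phi(a)\psi_{N\ell}(a)}\in k^\times.$$

For an idele $c$, put $\operatorname{div}c=\sum_w\operatorname{ord}_w(c_w)\,w$ and $\deg c=\deg\operatorname{div}c$. For a divisor $D$, let $\mathbb A(D)$ be the set of adeles with $\operatorname{ord}_wz_w\ge-\operatorname{ord}_wD$ for all $w$. We use Riemann–Roch in the following form.

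**(RR)** If $\deg D<0$, then $k\cap\mathbb A(D)=0$. If $\deg D>2g-2$, then every coset of $\mathbb A(D)$ contains exactly $q^{\deg D+1-g}$ elements of $k$.

**Lemma 1.** *The number $\zeta(\Phi)\in\mathbb Q$ is well defined. There is a constant $C=C(\Phi,\ell)$ such that, for all $c\in\mathbb A_f^\times$ and $N\in\mathbb Z$,*
$$\rho_N(c\star\Phi)=\begin{cases}0&\text{if }Ne+\deg c\le-C,\\(1-Q)\operatorname{St}(\Phi)(c)&\text{if }Ne+\deg c\ge C.\end{cases}$$

*Proof.* Put $t_n=\sum_{d(a)=n}\Phi(ca)$. Write $n=j+N\ell$ with $0\le j<\ell$, and let $\Psi_j=\Phi\mathbf 1_{d=j}$. Then $t_n=\sum_{a\in k}\Psi_j(c\varpi^Na)$. Each $\Psi_j$ is locally constant and compactly supported on $\mathbb A$, and vanishes at $0$.

By (RR), $t_n=0$ when $Ne+\deg c$ is sufficiently negative. When it is sufficiently positive, $t_n=\kappa_jq^{Ne+\deg c}$. The thresholds and the constants $\kappa_j$ do not depend on $c$.

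Hence $(1-QT^\ell)\sum t_nT^n$ is a Laurent polynomial, with value $\sum_n(t_n-Qt_{n-\ell})$ at $T=1$. Since $\rho_N(c\star\Phi)=\sum_{n\le(N+1)\ell}(t_n-Qt_{n-\ell})$, the lemma follows. ∎

Replacing $\Phi$ by $b\star\Phi$ with $b\in k^\times$ multiplies its series by $T^{-d(b)}$. So $\operatorname{St}(\Phi)$ is a function on $\mathcal C=\mathbb A^\times/k^\times$. It factors through a finite quotient, because $\operatorname{Pic}A$ is finite and $\Phi$ is fixed by an open subgroup of finite index in $\hat A^\times\times k_\infty^\times$. The map $\operatorname{St}$ commutes with the action of ideles.

Suppose that $\Phi(z)=\phi(z_f)$ does not depend on $z_\infty$; we write $\Phi=\phi\otimes1$. By (RR), $\sum_{a\ne0,\ d(a)\le n}\Phi(a)=\kappa q^{\delta n}-\phi(0)$ for large $n$, with $\kappa$ constant. Therefore
$$\operatorname{St}(\phi\otimes1)=-\phi(0).\tag{1}$$

**Lemma 2.** *For $\Phi\in\mathcal S_w$ the limit $\Gamma_w(\Phi)$ exists. Consequently $\langle R_N(\Phi)\rangle_w\to\Gamma_w(\Phi)^{1-Q}$.*

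*Proof.* Choose $\mathfrak a$ and $m\ge1$ so that $\Phi$ is invariant under translating $z_f$ by $\hat{\mathfrak a}$ and under multiplying $z_\infty$ by $1+\pi^mO_\infty$. If $w$ is finite, take $\operatorname{ord}_w\mathfrak a\ge1$. The space $V=\{b\in\mathfrak a:d(b)\le n-m\}$ has $\mathbb F_q$-dimension $s$ tending to infinity with $n$.

The set $\{a:d(a)=n,\ \Phi(a)\neq0\}$ is a finite union of cosets $a+V$. On each of them $\Phi$ is constant, and $|b/a|_w<1$ for $b\in V$. The polynomial $\prod_{b\in V}(T+b/a)$ is $\mathbb F_q$-linear. Its coefficient of $T^{q^i}$ is homogeneous of degree $q^s-q^i$ in the elements $b/a$. Hence
$$\prod_{b\in V}\langle a+b\rangle_w=\langle a\rangle_w^{q^s}\prod_{b\in V}(1+b/a)\equiv1\pmod{\pi_w^{q^{s-1}}}.$$
So the contribution of $\{d(a)=n\}$ tends to $1$. ∎

## 3. The Stickelberger map

Put $I_\infty=\mathbb A^\times$ and $I_v=\{c\in\mathbb A^\times:c_v\in O_v^\times\}$. The group $I_w$ preserves $\mathcal S_w$ and surjects onto $\mathcal C$. Let $\mathcal U_w$ be the quotient of $\mathcal S_w\otimes\mathbb Q$ by the span of the elements
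$$b\star\Phi-\Phi\qquad(b\in k^\times\cap I_w).\tag{H}$$
Together with additivity in $\Phi$, these relations encode the multiplication formulas. The group $\mathcal C$ acts on $\mathcal U_w$ with open stabilizers of finite index. So $\mathcal U_w\otimes\mathbb C$ is the direct sum of its eigenspaces for the finite order characters $\chi=\prod\chi_y$ of $\mathcal C$. Put
$$\mathcal X_\infty=\{\chi:\chi_\infty\ne1\}\cup\{1\},\qquad\mathcal X_v=\{\chi:\chi_\infty\ne1,\ \chi_v\ne1\}.$$

**Theorem C.** *Each $\chi$-eigenspace of $\mathcal U_w\otimes\mathbb C$ has dimension at most one, and $\operatorname{St}$ is nonzero on it exactly when $\chi\in\mathcal X_w$. The kernel of $\operatorname{St}$ on $\mathcal U_w$ is spanned by:*

* *(reflection) the functions $\phi\otimes1\in\mathcal S_w$ with $\phi(0)=0$;*
* *(Gross–Koblitz, only when $w=v$ is finite) the sums over orbits of $k_v^\times\subset\mathcal C$.*

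*Proof.* We use the local uniqueness argument of Tate and Weil. For a finite place $y$, put $\phi_y=\mathbf 1_{O_y}$ if $\chi_y$ is unramified, and $\phi_y=\chi_y\mathbf 1_{O_y^\times}$ otherwise. The dilates of $\phi_y$ span the locally constant compactly supported functions on $k_y$ that transform under $O_y^\times$ by $\chi_y$. (In the ramified case such functions vanish near $0$.)

Let $\Phi_\chi=(\bigotimes_y\phi_y)\otimes\chi_\infty$. For any $\Phi$, write $\Phi^{(\infty)}=\Phi$ and $\Phi^{(v)}=\Phi\cdot\mathbf 1_{z_v\in O_v^\times}$. By the local statement, the $I_w$-dilates of $\Phi_\chi^{(w)}$ span the part of $\mathcal S_w\otimes\mathbb C$ on which $\hat A^\times\times k_\infty^\times$ acts by $\chi$. Let $\mathbf e_\chi$ denote projection onto the $\chi$-eigenspace for $\mathcal C$. It follows that $\mathbf e_\chi\Phi_\chi^{(w)}$ spans $\mathbf e_\chi(\mathcal U_w\otimes\mathbb C)$.

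In $\mathcal U_\infty\otimes\mathbb C$ we have
$$\mathbf e_\chi\Phi_\chi=\frac1{h_A}\sum_c\chi(c)^{-1}\,c\star\Phi_\chi,\tag{2}$$
where $c\in\mathbb A_f^\times$ runs through representatives of $\operatorname{Pic}A$. On ideles, the function $\chi^{-1}\Phi_\chi$ depends only on the associated fractional ideal $\mathfrak b$. It equals $\chi(\mathfrak b)^{-1}$ if $\mathfrak b$ is integral and prime to the conductor, and $0$ otherwise. As $c$ and $a\in k^\times$ vary, the ideal of $ca$ runs through every fractional ideal $q-1$ times. Thus
$$\mathbf e_\chi\operatorname{St}(\Phi_\chi)=\frac{q-1}{h_A}\,L_A(0,\chi^{-1})\,\chi,\tag{3}$$
where $L_A$ is the Hecke $L$-function without its Euler factor at $\infty$.

For $\chi\neq1$, the complete $L$-function is finite and nonzero at $0$, by the functional equation and nonvanishing at $1$ [We]. So (3) vanishes exactly when $\chi_\infty=1$. For $\chi=1$, (3) equals $-1$ by (1). This proves the first assertion for $w=\infty$.

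Let $w=v$ be finite. If $\chi_v$ is ramified, then $\Phi_\chi^{(v)}=\Phi_\chi$. Otherwise $\Phi_\chi^{(v)}=\Phi_\chi-\iota_v^{-1}\star\Phi_\chi$, which multiplies (3) by $1-\chi(\iota_v)^{-1}$. This proves the first assertion for $v$.

The complexified kernel is therefore the sum of the eigenspaces with $\chi\notin\mathcal X_w$. It contains the reflection elements by (1).

For $w=\infty$, consider $\chi\neq1$ with $\chi_\infty=1$. The right side of (2) has the form $\phi\otimes1$. Moreover $\phi(0)=0$: either some $\phi_y(0)=0$, or $\chi$ is a nontrivial character of $\operatorname{Pic}A$.

For $w=v$, the eigenspaces with $\chi_\infty=1$ are spanned by functions $\phi\otimes1\in\mathcal S_v\otimes\mathbb C$, and these have $\phi(0)=0$. The sum of the eigenspaces with $\chi_v=1$ is the space of $k_v^\times$-invariants, which is spanned by the orbit sums.

All the spaces involved are defined over $\mathbb Q$, so the theorem follows. ∎

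## 4. Interpolation

Call a sequence $(s_N)$ in $\bar k$ *$Q$-polynomial* if, for all large $N$,
$$s_N=\sum_{i=1}^Ba_ib_i^{Q^N}$$
with fixed $a_i,b_i\in\bar k$. Call it *$Q$-rational* if, for all large $N$, it is a quotient of two $Q$-polynomial sequences with nonzero denominator. The eventually nonzero $Q$-rational sequences form a multiplicative group.

**Lemma 3.** *Let $(s_N)$ be a $Q$-rational sequence in $k^\times$. There are $B$ and $N_0$ such that, for all but finitely many places $\mathfrak p$, any $B$ consecutive integers $\ge N_0$ include an $N$ with $\operatorname{ord}_{\mathfrak p}s_N=0$.*

*Proof.* For $N\ge N_0$, write $s_N=t_N/t_N'$ with $t,t'$ both $Q$-polynomial, and write $t_Nt'_N=\sum_{i=1}^Ba_ib_i^{Q^N}$. The map $b\mapsto b^{Q^N}$ is $\mathbb F_Q$-linear. So we may take the $b_i$ linearly independent over $\mathbb F_Q$, with $a_1\ne0$. The Moore determinant $\Delta=\det(b_i^{Q^j})_{1\le i\le B,\,0\le j<B}$ is then nonzero.

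Work in a finite extension of $k$ containing all the constants in these expressions. At almost every place of it, these constants are integral and $a_1\Delta$ is a unit. At such a place the matrix $(b_i^{Q^{N+j}})$ has unit determinant $\Delta^{Q^N}$. Hence one of the products $t_{N+j}t'_{N+j}$ with $0\le j<B$ is a unit. Both factors are integral, so both are units. ∎

**Lemma 4.** *Let $J/\mathbb F_q$ be a geometrically integral variety, $F$ its $Q$-power Frobenius, and $b\in J(\bar k)$. If a rational function $\varphi$ on $J_{\bar k}$ is regular at $F^Nb$ for all $N\ge N_0$, then $(\varphi(F^Nb))$ is $Q$-rational.*

*Proof.* An affine open set over $\mathbb F_q$ containing $b$ contains every $F^Nb$, so assume $J$ is affine. Evaluating an element of $\bar k[J]$ at $F^Nb$ gives a $Q$-polynomial sequence.

The Zariski closure $Z$ of the orbit $\{F^Nb:N\ge N_0\}$ has dimension at most one, since $\operatorname{trdeg}_{\mathbb F_q}\bar k=1$. Choose an orbit point on each irreducible component of $Z$. Write $\varphi=\varphi_1/\varphi_2$ with $\varphi_i\in\bar k[J]$ and $\varphi_2$ nonzero at these finitely many points.

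If the orbit is finite, $\varphi_2$ has no zero on it. Otherwise the points $F^Nb$ are distinct, and $\varphi_2$ vanishes at only finitely many of them. ∎

**Proposition 5.** *Let $\Psi:\mathbb A\to\mathbb Z$ be locally constant and compactly supported, with $\Psi(0)=0$ and Haar integral $\int\Psi=0$. Then the sequence*
$$P_N(\Psi)=\prod_{a\in k^\times}a^{\Psi(\varpi^Na)}$$
*is $Q$-rational.*

*Proof.* **Step 1: reduction.** Choose an idele $c$ and an effective divisor $\mathfrak m\ne0$ so that $\Psi$ is invariant under translation by $c^{-1}\mathbb A(0)$ and supported in $c^{-1}\mathbb A(\mathfrak m)$. By the hypotheses, $\Psi$ is an integer combination of functions $\mathbf 1_{c^{-1}\alpha}-\mathbf 1_{c^{-1}\alpha'}$, where $\alpha,\alpha'$ are nonzero classes in $\mathbb A(\mathfrak m)/\mathbb A(0)$. We may assume that $\Psi$ is one such function.

Put $c_N=c\varpi^N$ and $D_N=\operatorname{div}c_N$. Take $N$ so large that $\deg D_N>2g-2$. The space $V_N=k\cap\mathbb A(D_N)$ has dimension $n=n_N=\deg D_N+1-g$, and $n_{N+1}=n_N+e$.

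Let $E_N(T)=\prod_{a\in V_N}(T+a)$. By (RR), there are $x,x'\in k$, depending on $N$, with $c_Nx\in\alpha$ and $c_Nx'\in\alpha'$. Neither lies in $V_N$, and
$$P_N(\Psi)=E_N(x)/E_N(x').$$

**Step 2: residues.** Let $\xi_i\in X(\bar k)$ be the point with $a(\xi_i)=a^{q^i}$ for all $a\in k$. These points are distinct and lie outside $X(\bar{\mathbb F}_q)$. On $X_{\bar k}$ consider the line bundle
$$\mathcal L_N=\mathcal O(\xi_0+\dots+\xi_n-D_N),\qquad\deg\mathcal L_N=2-g.$$
Multiplication by $c_N^{-1}$ trivializes it along $\mathfrak m$.

A section of $\mathcal L_N^{-1}$ is an element of $V_N\otimes\bar k$ vanishing at $\xi_0,\dots,\xi_n$. It is zero, because the Moore determinant of a basis of $V_N$ is nonzero. Let $\Omega$ be the canonical bundle. By Serre duality and Riemann–Roch, $H^1(\Omega\otimes\mathcal L_N)=0$, and $H^0(\Omega\otimes\mathcal L_N)$ is spanned by one nonzero differential $\eta_N$.

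Put $r_i=\operatorname{Res}_{\xi_i}\eta_N$. These residues are not all zero, since $H^0(\Omega(-D_N))=0$. For $a\in V_N$, the residue theorem applied to $a\eta_N$ gives $\sum_{i=0}^nr_ia^{q^i}=0$. As $\#V_N=q^n$, we get $\sum r_iT^{q^i}=\kappa E_N(T)$ with $\kappa\ne0$.

Define a linear form on $H^0(\Omega|_{\mathfrak m})$, independent of $N$, by
$$\lambda_\alpha(\eta)=\sum_{P\in\operatorname{supp}\mathfrak m_{\bar k}}\operatorname{Res}_P(\alpha\eta).$$
At points of $X(\bar{\mathbb F}_q)$ we have $x\eta_N=(c_Nx)(c_N^{-1}\eta_N)$, and the second factor is regular. So the residue theorem applied to $x\eta_N$ gives $\kappa E_N(x)=-\lambda_\alpha(c_N^{-1}\eta_N)$. The same holds for $x'$ and $\alpha'$. Therefore
$$P_N(\Psi)=\frac{\lambda_\alpha(c_N^{-1}\eta_N)}{\lambda_{\alpha'}(c_N^{-1}\eta_N)},\tag{4}$$
with nonzero denominator.

**Step 3: a rational function.** Let $\operatorname{Pic}_{\mathfrak m}$ be the $\mathbb F_q$-scheme of line bundles on $X$ trivialized along $\mathfrak m$. It carries a universal family. Its degree zero part $J$ is the generalized Jacobian, a smooth geometrically connected commutative group ([BLR, Ch. 8], [S, Ch. V]).

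On the component of degree $2-g$, the condition $H^1(\Omega\otimes\mathcal L)=0$ is open. On this open set the spaces $H^0(\Omega\otimes\mathcal L)$ form a line bundle, by cohomology and base change. Through the trivialization along $\mathfrak m$, the forms $\lambda_\alpha$ and $\lambda_{\alpha'}$ give sections of its dual. Their ratio is a rational function $\varphi$.

Let $p_N\in\operatorname{Pic}_{\mathfrak m}(\bar k)$ be the class of $(\mathcal L_N,c_N^{-1})$. By (4), $\varphi$ is regular at $p_N$ and $\varphi(p_N)=P_N(\Psi)$.

**Step 4: a Frobenius orbit.** The point $p_{N+1}-p_N\in J(\bar k)$ is the class of
$$\mathcal O(\xi_{n_N+1}+\dots+\xi_{n_N+e}-\ell\infty),$$
trivialized by $\varpi^{-1}$. The $Q$-power Frobenius $F$ sends $\xi_i$ to $\xi_{i+e}$ and fixes the $\mathbb F_q$-rational data $\ell\infty$ and $\varpi$. Hence $p_{N+2}-p_{N+1}=F(p_{N+1}-p_N)$.

On $J(\bar k)$ the map $F$ is bijective, and $F-1$ is surjective by Lang's theorem [S, Ch. VI]. So there is $b\in J(\bar k)$ with $p_{N+1}-p_N=F^{N+1}b-F^Nb$ for all large $N$. Thus $p_N=p_*+F^Nb$ for a fixed point $p_*$. Now apply Lemma 4 to the function $\varphi(p_*+\cdot)$ on $J_{\bar k}$. ∎

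**Proposition 6.** *Let $\Phi\in\mathcal S$.*

1. *For every period $\ell$, the sequence $R_{N+1}(\Phi)/R_N(\Phi)$ is $Q$-rational.*
2. *If $\operatorname{St}(\Phi)=0$, then $R_N(m\Phi)$ is $Q$-rational for some $m\ge1$ and some period $\ell$.*

*Proof.* Let $\Theta\in\mathcal S$ have period $\ell$. Multiplication by $\varpi^{-1}$ preserves $\Theta$ and scales Haar measure by $Q$. Hence $\int\Theta\psi_j=0$ for every $j$. The function $\psi_j-\psi_0$ vanishes when $|d(z)|$ is large. So $\Theta(\psi_j-\psi_0)$, extended by zero to $\mathbb A$, satisfies the hypotheses of Proposition 5.

Part 1 follows, because $R_{N+1}(\Phi)/R_N(\Phi)=P_N\big(\Phi(\psi_\ell-\psi_0)\big)$.

For part 2, use Theorem C with $w=\infty$. A positive multiple of $\Phi$ is a sum of test functions of the forms $b\star\Theta-\Theta$ with $b\in k^\times$ and $\Theta\in\mathcal S$, and $\phi\otimes1$ with $\phi(0)=0$. Take a common period of all these functions.

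For the first form, the substitution $a\mapsto a/b$ gives
$$R_N(b\star\Theta-\Theta)=b^{-\rho_N(b\star\Theta)}\,P_N\big(\Theta(\psi_{d(b)}-\psi_0)\big).$$
The exponent of $b$ is eventually constant by Lemma 1, so this sequence is $Q$-rational.

For the second form, $\phi(z_f)\psi_0(z)$ is locally constant and compactly supported on all of $\mathbb A$, with the convention $d(z)=-\infty$ when $z_\infty=0$. It vanishes at $0$ and has integral zero. So $R_N(\phi\otimes1)=P_N(\phi\psi_0)$ is $Q$-rational. ∎

## 5. Mahler's method

We use the following theorem.

**Theorem (Fernandes [F]).** *Let $K$ be a finite extension of $\mathbb F_q(T)$ inside the completed algebraic closure of $\mathbb F_q((1/T))$, and let $Q\ge2$ be an integer. Let $\mathbf y=(y_1,\dots,y_n)^{\mathsf T}$ have entries in $K[[t]]$ that converge near $0$. Suppose that $\mathbf y(t^Q)=\mathsf B(t)\mathbf y(t)$ with $\mathsf B\in\mathrm{GL}_n(K(t))$. Let $\alpha\in K$ satisfy $0<|\alpha|<1$, and suppose that no $\alpha^{Q^j}$ with $j\ge0$ is a pole of $\mathsf B$ or $\mathsf B^{-1}$. Then*
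$$\operatorname{trdeg}_KK(y_1(\alpha),\dots,y_n(\alpha))=\operatorname{trdeg}_{K(t)}K(t)(y_1,\dots,y_n).$$

It applies inside $\mathbb C_w$ for every place $w$: take $T=1/\pi_w$.

**Proposition 7.** *For $1\le i\le r$, let $(R_{i,N})_N$ be a sequence in $k^\times$. Suppose that $R_{i,N+1}/R_{i,N}$ is $Q$-rational and that $\langle R_{i,N}\rangle_w\to\gamma_i$.*

1. *If $(R_{i,N})_N$ is itself $Q$-rational, then $\gamma_i\in\bar k$.*
2. *If $\gamma_1,\dots,\gamma_r$ are algebraically dependent over $k$, then there are $h\ge1$ and $0\ne m\in\mathbb Z^r$ such that $N\mapsto\prod_i\langle R_{i,hN}\rangle_w^{m_i}$ is $Q^h$-rational.*

*Proof.* **From sequences to functions.** Choose a finite extension $K\subset\bar k$ of $k$ containing all constants in the given $Q$-rational expressions. Enlarge it so that it contains its residue field $\mathbb F$ at the place induced by $\mathbb C_w$. Choose $h$ with $\mathbb F\subset\mathbb F_{Q^h}$. Replacing $R_{i,N}$ by $R_{i,hN}$ and $Q$ by $Q^h$ preserves the hypotheses, with constants still in $K$. So we may assume $\mathbb F\subset\mathbb F_Q$ and prove part 2 with $h=1$.

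Let $u\in K$ be a uniformizer, and put $u_N=u^{Q^N}$. For $b\in K\subset\mathbb F((u))$, let $\tilde b\in\mathbb F((t))$ be the series with $\tilde b(u)=b$. Then
$$\tilde b(t^Q)=\tilde b(t)^Q,\qquad\tilde b(u_N)=b^{Q^N}.$$
Let $\tilde K=\{\tilde b:b\in K\}$, and let $L$ be the compositum of $K$ and $\tilde K$ in $K((t))$. The field $L$ is stable under $\sigma:f(t)\mapsto f(t^Q)$, and its elements converge on punctured neighbourhoods of $0$. For large $N$, the $Q$-rational sequences with constants in $K$ are exactly the sequences $f(u_N)$ with $f\in L$.

**One-unit parts.** Put $M=(q_w-1)\operatorname{ord}_u\pi_w$. Suppose that $f\in L$ and that $s_N=f(u_N)\in k^\times$ for large $N$. If $ct^\nu$ is the leading term of $f$, then $\operatorname{ord}_us_N=\operatorname{ord}_uc+\nu Q^N$ for large $N$. Hence
$$\langle s_N\rangle_w^M=f^*(u_N),\qquad\text{where }f^*=f^M\big(\pi_w^{\operatorname{ord}_uc}\,\tilde\pi_w^{\,\nu}\big)^{1-q_w}\in L.$$
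These values have absolute value one, so $f^*$ has order zero at $t=0$. Thus $\langle s_N\rangle_w^M\to f^*(0)\in K$. This proves part 1.

**The Mahler system.** Apply the last paragraph to $s_N=R_{i,N+1}/R_{i,N}$. We obtain $f_i\in L\cap(1+tK[[t]])$ with $f_i(u_N)=\langle R_{i,N+1}/R_{i,N}\rangle_w^M$. The product
$$G_i(t)=\prod_{j\ge0}f_i(t^{Q^j})\in1+tK[[t]]$$
converges near $0$. It satisfies $\sigma G_i=G_i/f_i$ and, for large $N$,
$$G_i(u_N)=\big(\gamma_i/\langle R_{i,N}\rangle_w\big)^M.\tag{5}$$

The extension $\tilde K/\mathbb F(t)$ is finite and separable, since $u$ is a uniformizer. Choose a basis $\beta_1=1,\beta_2,\dots,\beta_n$ of it inside $\mathbb F[[t]]$. By separability, the elements $\sigma\beta_j=\beta_j^Q$ form another basis. Both families are bases of $L/K(t)$, because $K$ and $\mathbb F((t))$ are linearly disjoint over $\mathbb F$.

For each $i$, the elements $\sigma\beta_j/f_i$ therefore form a basis of $L/K(t)$. So the vector $(\beta_jG_i)_{i,j}$ satisfies a system as in Fernandes's theorem. For large $N$, the point $\alpha=u_N$ meets the hypotheses. The $\beta_j$ are algebraic over $K(t)$ and have values in $K$ at $u_N$. By (5), algebraic dependence of the $\gamma_i$ implies algebraic dependence of the $G_i$ over $K(t)$, and hence over $L$.

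**A monomial relation.** Take a relation $\sum_{\mu\in S}c_\mu G^\mu=0$ with $c_\mu\in L^\times$ and $S\subset\mathbb Z^r$ nonempty of minimal size. Dividing by one term, assume $0\in S$ and $c_0=1$. Apply $\sigma$ and subtract. The resulting relation is shorter, so all its coefficients vanish. Thus each $c_\mu G^\mu$ is fixed by $\sigma$.

A Laurent series fixed by $\sigma$ is constant. Hence $G^\mu\in L$ for some $\mu\ne0$. By (5),
$$\prod_i\langle R_{i,N}\rangle_w^{M\mu_i}=\frac{\prod_i\gamma_i^{M\mu_i}}{G^\mu(u_N)}$$
for large $N$. Taking one such $N$ shows that the numerator is algebraic. So this sequence is $Q$-rational. ∎

## 6. Proof of Theorem B

**Algebraicity.** Let $\Phi\in\mathcal S_w$ satisfy $\operatorname{St}(\Phi)=0$. By Proposition 6(2), Proposition 7(1) and Lemma 2, a nonzero power of $\Gamma_w(\Phi)$ is algebraic. So $\Gamma_w(\Phi)$ is algebraic.

**Independence.** Suppose that the functions $\operatorname{St}(\Phi_i)$ are linearly independent but the values $\Gamma_w(\Phi_i)$ are algebraically dependent. Take a common period $\ell$. By Lemma 2 and Propositions 6(1) and 7(2), there are $h\ge1$ and a nontrivial integer combination $\Phi=\sum m_i\Phi_i$ such that
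$$s_N=\langle R_{hN}(\Phi)\rangle_w$$
is $Q^h$-rational. After multiplying $\Phi$ by $q_w-1$, each $s_N$ equals $R_{hN}(\Phi)$ times a power of $\pi_w$. In particular $s_N\in k^\times$. By assumption, $\operatorname{St}(\Phi)\ne0$.

For all but finitely many finite places $\mathfrak p$, the element $\pi_w$ is a $\mathfrak p$-unit and $\Phi$ is the product of $\mathbf 1_{O_{\mathfrak p}}(z_{\mathfrak p})$ with a function of the other components. For such $\mathfrak p$ and all $a\in k^\times$,
$$\Phi(a)\operatorname{ord}_{\mathfrak p}a=\sum_{j\ge1}\Phi(\iota_{\mathfrak p}^{-j}a).$$
Hence
$$\operatorname{ord}_{\mathfrak p}s_N=\sum_{j\ge1}\rho_{hN}(\iota_{\mathfrak p}^{-j}\star\Phi).$$
Let $C$ be the constant of Lemma 1, which does not depend on $\mathfrak p$. Suppose that
$$\deg\mathfrak p+C\le hNe\le2\deg\mathfrak p-C.\tag{6}$$
Then the terms with $j\ge2$ vanish, and
$$\operatorname{ord}_{\mathfrak p}s_N=(1-Q)\operatorname{St}(\Phi)(\iota_{\mathfrak p}^{-1}).$$

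By the Chebotarev density theorem, every element of a finite quotient of $\mathcal C$ is the image of $\iota_{\mathfrak p}^{-1}$ for infinitely many $\mathfrak p$. So the right side is nonzero for places $\mathfrak p$ of arbitrarily large degree. For these places, (6) gives arbitrarily long runs of large integers $N$ with $\operatorname{ord}_{\mathfrak p}s_N\ne0$. This contradicts Lemma 3.

**The ideal of relations.** For arbitrary $\Phi_i\in\mathcal S_w$, let $\Lambda=\{m\in\mathbb Z^r:\sum m_i\operatorname{St}(\Phi_i)=0\}$. This lattice is saturated, so $\mathbb Z^r=\Lambda\oplus\Lambda'$ for some $\Lambda'$. The monomials with exponents in $\Lambda$ are algebraic. Those with exponents in a basis of $\Lambda'$ are algebraically independent. All assertions of Theorem B follow. ∎

## 7. The classical gamma functions

For a fractional ideal $\mathfrak a$, let $\mathfrak a_n=\{a\in\mathfrak a:d(a)=n,\ \operatorname{sgn}a=1\}$. For $y=\sum y_nq^n\in\mathbb Z_p$ with $0\le y_n<q$, and $x\in k\setminus\mathfrak a$, put
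$$\Pi_{\mathfrak a,\infty}(y)=\prod_{n\ge0}\prod_{a\in\mathfrak a_n}\langle a\rangle_\infty^{y_n},\qquad\Pi_{\mathfrak a,\infty}(x,y)=\prod_{n\ge0}\prod_{a\in\mathfrak a_n}\Big(1+\frac xa\Big)^{-y_n}.$$
If $v$ is finite, $\mathfrak a$ is prime to $v$ and $x\in O_v$, put
$$\Pi_{\mathfrak a,v}(y)=\prod_{n\ge0}\Big(-\prod_{a\in\mathfrak a_n}a_\flat\Big)^{y_n},\qquad\Pi_{\mathfrak a,v}(x,y)=\prod_{n\ge0}\prod_{a\in\mathfrak a_n}\Big(\frac{a_\flat}{(x+a)_\flat}\Big)^{y_n}.$$
These are the arithmetic and two-variable factorials. The geometric factorial is the case $y=1/(1-q)$. The gamma functions are monomials in these, up to the shift $y\mapsto y-1$ and factors in $k^\times$.

Fix $\ell\ge1$. For $j\in\mathbb Z/\ell$, let $[x,\mathfrak a,j]$ be the indicator function of
$$\{z:\ z_f\in x+\hat{\mathfrak a},\ \operatorname{sgn}z_\infty=1,\ d(z)\equiv j\bmod\ell\}.$$
If $(q^\ell-1)y\in\mathbb Z$, then the digits of $y$ are eventually periodic: $y_n=\bar y_{n\bmod\ell}$ for large $n$. We then have
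$$\Pi_{\mathfrak a,w}(y)\sim\Gamma_w\Big(\sum_j\bar y_j[0,\mathfrak a,j]^{(w)}\Big),\qquad\Pi_{\mathfrak a,w}(x,y)\sim\Gamma_w\Big(\sum_j\bar y_j\big([0,\mathfrak a,j]-[x,\mathfrak a,j]\big)^{(w)}\Big).\tag{7}$$
Indeed, for large $n$, the set $x+\mathfrak a_n$ consists of the elements of $x+\mathfrak a$ with $d=n$ and sign $1$. When $w=v$, this set meets each residue class modulo $v$ in the same power of $q$ elements, so the product of its $v$-units is $-1$ modulo $v$. Hence the factors of degree $n$ on the two sides of (7) agree for large $n$.

Other conventions, such as several admissible signs or digits in base $q^\delta$, also lead to test functions. Theorem B covers them too.

For a nonzero ideal $\mathfrak n\subset A$, put
$$U_{\mathfrak n}=\{u\in\hat A^\times:u\equiv1\bmod\mathfrak n\},\qquad W_\ell=\pi^{\ell\mathbb Z}(1+\pi O_\infty),\qquad\mathcal G_{\mathfrak n,\ell}=\mathbb A^\times/k^\times(U_{\mathfrak n}\times W_\ell).$$

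**Corollary D.** *Let $w$ be $\infty$ or a finite place not dividing $\mathfrak n$. Consider the field generated over $k$ by all $\Pi_{\mathfrak a,w}(y)$ and $\Pi_{\mathfrak a,w}(x,y)$ with $x\in\mathfrak n^{-1}\mathfrak a\setminus\mathfrak a$ and $(q^\ell-1)y\in\mathbb Z$. Here $\mathfrak a$ runs over all fractional ideals, prime to $w$ if $w$ is finite.*

1. *Its transcendence degree is the number of characters of $\mathcal G_{\mathfrak n,\ell}$ lying in $\mathcal X_w$.*
2. *For $w=\infty$ this number is*
$$1+h_A\,\#(A/\mathfrak n)^\times\Big(\ell\,\frac{q^\delta-1}{q-1}-\frac1{(q-1)^\epsilon}\Big),$$
*where $\epsilon=0$ if $\mathfrak n=A$ and $\epsilon=1$ otherwise.*
3. *If $x\in k\setminus\mathfrak a$ and $y\in\mathbb Q\cap\mathbb Z_p$ is not a nonnegative integer, then $\Pi_{\mathfrak a,\infty}(y)$ and $\Pi_{\mathfrak a,\infty}(x,y)$ are transcendental.*

*Proof.* Apply (7), in particular with $y=q^j/(1-q^\ell)$. By Theorem B, the transcendence degree is the rank of the functions $\operatorname{St}([x,\mathfrak a,j]^{(w)})$ with $x\in\mathfrak n^{-1}\mathfrak a$.

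Let $\mathcal T$ be the complex span of the indicator functions of all sets $(x+\hat{\mathfrak a})\times bW_\ell$ with $x\in\mathfrak n^{-1}\mathfrak a$. It is stable under ideles and fixed pointwise by $U_{\mathfrak n}\times W_\ell$. It contains $\Phi_\chi$ for each character $\chi$ of $\mathcal G_{\mathfrak n,\ell}$, as one sees by taking $\mathfrak a=\mathfrak n$. By Theorem C and its proof, $\operatorname{St}(\mathcal T)$ is spanned by the characters of $\mathcal G_{\mathfrak n,\ell}$ in $\mathcal X_\infty$.

By weak approximation, each generator of $\mathcal T$ is a $k^\times$-dilate of some $[x,\mathfrak a,j]$, with $\mathfrak a$ prime to $w$ if $w$ is finite. This proves part 1 for $w=\infty$. For $w=v$ we have
$$[x,\mathfrak a,j]^{(v)}=[x,\mathfrak a,j]-\iota_v^{-1}\star[x,\mathfrak a,j].$$
This operation kills exactly the characters with $\chi_v=1$, which proves part 1 for $v$.

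For part 2, use the exact sequence
$$1\to\mathbb F_q^\times\to(A/\mathfrak n)^\times\times k_\infty^\times/W_\ell\to\mathcal G_{\mathfrak n,\ell}\to\operatorname{Pic}A\to1.$$
We have $\#(k_\infty^\times/W_\ell)=\ell(q^\delta-1)$, and exactly $h_A\#(A/\mathfrak n)^\times/(q-1)^\epsilon$ characters have $\chi_\infty=1$. The formula follows.

For part 3, choose $\ell$ with $(q^\ell-1)y\in\mathbb Z$. The sum of the dilates of $[x,\mathfrak a,j]$ over $k_\infty^\times/W_\ell$ is $\mathbf 1_{x+\hat{\mathfrak a}}\otimes1$. By (1), for either test function in (7) the corresponding sum of Stickelberger functions is $-\sum_j\bar y_j\ne0$. Now apply Theorem B. ∎

For $A=\mathbb F_q[\theta]$, part 2 is the formula of [W1]. For the same ring, with $\mathfrak n=A$ and $w=v$, part 1 gives $\ell-\gcd(\ell,\deg v)$, the formula of [CWY].

## 8. Proof of Theorem A

Let $A=\mathbb F_q[\theta]$, $\pi=1/\theta$ and $\ell=1$. Write $[x]=[x,A,0]$ for $x\in\mathfrak n^{-1}A/A$. Identify $\mathcal G_{\mathfrak n,1}$ with $\mathcal G=(A/\mathfrak n)^\times$ through $\hat A^\times$.

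Put $B(x)=1$ if the fractional part of $x$ is nonzero with sign $1$, and $B(x)=0$ otherwise. Counting the elements of sign $1$ in $x+A$ gives
$$\operatorname{St}([x])(u)=B(u^{-1}x)-\frac1{q-1}\qquad(u\in\mathcal G).\tag{8}$$
Up to $u\mapsto u^{-1}$, this is Wei's geometric Stickelberger function.

Let $\tau[x]=[v^{-1}x]$, with the inverse taken modulo $\mathfrak n$. The part of $[x]$ supported on $v\mid z_v$ is a $k^\times$-dilate of $\tau[x]$. Hence
$$\operatorname{St}([x]^{(v)})=\operatorname{St}\big((1-\tau)[x]\big).\tag{9}$$
In particular $\operatorname{St}([0]^{(v)})=0$. So (7) and Theorem B give $\Gamma_v^{\rm geo}(x)\sim\Gamma_v([x]^{(v)})^{-1}$.

**Part 1.** By (9) and the proof of Corollary D, the transcendence degree is the number of characters of $\mathcal G$ that are nontrivial both on $\mathbb F_q^\times$ and at $v$. Inclusion–exclusion gives the formula.

**Part 2.** By [W1, §4.3], the kernel $\mathcal K$ of the map (8) on $\mathbb Q[\mathfrak n^{-1}A/A]$ is spanned by the reflection elements with $x\ne0$ and the multiplication elements. It is stable under $\tau$, and $\tau^f=1$.

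By Theorem B and (9), the monomial with exponent vector $\mathbf m$ is algebraic exactly when $(1-\tau)\mathbf m\in\mathcal K$. Averaging over the powers of $\tau$ shows that this holds exactly when $\mathbf m$ is the sum of an element of $\mathcal K$ and a $\tau$-invariant vector. The invariant vectors are spanned by the Gross–Koblitz elements.

**Part 3.** Let $\mathcal M\subset\mathcal G$ be the set of classes whose remainder modulo $\mathfrak n$ is monic. By (8), (9) and Theorem B,
$$\Gamma_v^{\rm geo}(a/\mathfrak n)\text{ is algebraic}\iff v\mathcal M=\mathcal M.$$
It remains to find the stabilizer of $\mathcal M$. This stabilizer also arises in the $\infty$-adic theory of soliton $t$-modules [BP].

In each exceptional case $\mathcal M$ is a subgroup, and so is its own stabilizer:

* for $q=2$, $\mathcal M=\mathcal G$;
* for $q=3$ and $\mathfrak n=T(T-1)$, $\mathcal M=\{1,T+1\}$;
* for $q=4$ and $\mathfrak n=T(T-1)$, $\mathcal M=\{1,T+\omega,T+\omega^2\}$, where $\omega^2+\omega+1=0$;
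* for $q=3$ and $\mathfrak n=\theta^3-\theta$, $\mathcal M=\{b:b(0)b(1)b(-1)=1\}$.

We show that the stabilizer is trivial in every other case. So let $q\ge3$. Factor $\mathfrak n=\mathfrak n_1\cdots\mathfrak n_s$ into powers of distinct monic primes $\mathfrak p_i$. Put $\mathcal G_i=(A/\mathfrak n_i)^\times$, and write characters of $\mathcal G$ as $\chi=(\chi_1,\dots,\chi_s)$.

Call $\chi$ *good* if it is nontrivial on $\mathbb F_q^\times$ and
$$\chi(\mathfrak p_i):=\prod_{j\ne i}\chi_j(\mathfrak p_i)\ne1\quad\text{whenever }\chi_i=1.$$
For good $\chi$, with $L_A$ the primitive Dirichlet $L$-function, we have
$$\sum_{b\in\mathcal M}\chi(b)=L_A(0,\chi)\prod_{i:\ \chi_i=1}\big(1-\chi(\mathfrak p_i)\big)\ne0.$$
So good characters are trivial on the stabilizer. It suffices to show that the group $Y$ they generate is all of $\hat{\mathcal G}$. We use a simple fact: if a subset contains more than half of a coset of a finite abelian group $E$, then every element of $E$ is a quotient of two members of that subset.

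*Case 1: some factor, say $\mathfrak n_1$, has degree at least $2$.* Let $E$ be the group of characters of $\mathcal G_1$ trivial on $\mathbb F_q^\times$. Then $\#E\ge q\ge3$, so the nontrivial characters make up more than half of any coset of $E$. The map
$$\hat{\mathcal G}\to\widehat{\mathbb F_q^\times}\times\hat{\mathcal G}_2\times\dots\times\hat{\mathcal G}_s,\qquad\chi\mapsto(\chi|_{\mathbb F_q^\times},\chi_2,\dots,\chi_s),$$
is surjective with kernel $E$.

If all coordinates of a tuple are nontrivial, then every lift with $\chi_1\ne1$ is good. Taking quotients of lifts gives $E\subset Y$. Taking quotients of such tuples shows that the image of $Y$ contains each factor $\hat{\mathcal G}_i$, $i\ge2$, of order at least $3$.

If $\#\mathcal G_i=2$, then $\mathfrak p_i$ is linear, so it is not congruent to a constant modulo $\mathfrak n_1$. Some element of $E$ is then nontrivial at $\mathfrak p_i$. Hence the nontrivial characters in any coset of $E$ take at least two values at $\mathfrak p_i$. So a tuple whose only trivial coordinate is $\chi_i$ also has a good lift, and the image of $Y$ contains this factor too.

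Modulo the factors $\hat{\mathcal G}_i$ with $i\ge2$, the image contains every nontrivial character of $\mathbb F_q^\times$. Thus $Y=\hat{\mathcal G}$.

*Case 2: every $\mathfrak n_i$ is linear.* If $s=1$, then $\mathcal M=\{1\}$ and there is nothing to prove. Let $s\ge2$, identify each $\mathcal G_i$ with $\mathbb F_q^\times$, and let $\gamma$ generate its character group.

If $q\ge5$, choose nontrivial $\chi_2,\dots,\chi_s$ with product $\gamma$. If $q=4$ and $s\ge3$, choose them nontrivial with product $1$. In both cases $\chi_1=\gamma$ and $\chi_1=\gamma^2$ give good characters. So $\hat{\mathcal G}_1\subset Y$, and by symmetry $Y=\hat{\mathcal G}$.

If $q=4$, $s=2$ and $\mathfrak p_1-\mathfrak p_2\ne1$, then $(\gamma,1)$ and $(1,\gamma)$ are good, so again $Y=\hat{\mathcal G}$.

The remaining possibilities are $q=4$ with $s=2$ and $\mathfrak p_1-\mathfrak p_2=1$, and $q=3$ with $s\in\{2,3\}$. These are the exceptional cases. ∎
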